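# Single-pass matching beyond the log-star bound, and denser Ruzsa–Szemerédi graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We improve both the upper and the lower bound on the space needed to find a near-maximum matching in one pass over an adversarially ordered edge stream. For every fixed $\varepsilon>0$, we give a deterministic polynomial-time $(1-\varepsilon)$-approximation in $O(n^2/\log^{(h)}n)$ bits, where the number $h$ of iterated logarithms depends only on $\varepsilon$. The previous best bound was $n^2/2^{\Omega(\log^*n)}$, with exponential time. We also construct Ruzsa–Szemerédi graphs with $n^{\Omega(1/\log\log\log n)}$ induced matchings of linear size, improving the bound $n^{\Omega(1/\log\log n)}$ from 2002. This raises the space lower bound to $n^{1+\Omega(1/\log\log\log n)}$.

## 1. Introduction

Let $\mu(G)$ be the maximum matching size of $G$. Write $\log^{(h)}$ for the $h$-fold iterate of $\max\{1,\log_2x\}$ and $\exp^{(h)}$ for the $h$-fold iterate of $2^x$. Put $\operatorname{tow}(h)=\exp^{(h)}(1)$. Space is measured in bits.

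A subgraph $H$ of an $n$-vertex graph $G$ is an **$\alpha$-matching cover** [GKK] if $\mu(H[A,B])\ge\mu(G[A,B])-\alpha n$ for all disjoint vertex sets $A,B$. A **Ruzsa–Szemerédi (RS) graph** is a graph whose edges are partitioned into induced matchings of equal size.

### Previous results

**Upper bounds.** Assadi, Behnezhad, Khanna and Li [ABKL] gave the first single-pass algorithms that beat the ratio $1/2$ in $o(n^2)$ space. They obtain a $(1-o(1))$-approximation in space

- $n^2/(\log^*n)^{\Omega(1)}$, with randomization and polynomial time;
- $n^2/2^{\Omega(\log^*n)}$, deterministically and in exponential time.

To my knowledge these remain the best bounds for every fixed ratio above $1/2$. Their method cuts the stream into $k$ batches and needs error $O(1/k)$ on each batch. The known bounds for that accuracy involve a tower of height $\Theta(\log k)$. This limits the saving to $2^{O(\log^*n)}$, even for fixed $\varepsilon$.

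**Lower bounds.** Fischer et al. [F+] constructed RS graphs with $n^{\Omega(1/\log\log n)}$ induced matchings of linear size. This is still quoted as the record in [LNNS]. Goel, Kapralov and Khanna [GKK] enlarged the matchings and deduced that any fixed ratio above $2/3$ needs $n^{1+\Omega(1/\log\log n)}$ space. Later work lowered the ratio but did not raise the space bound. It culminated in the theorem of Assadi, Jiang and Xiang [AJX] that $n\operatorname{polylog}n$ space cannot beat $1/2$.

### New results

**Theorem 1.** There are absolute constants $C,c>0$ such that, for all $\alpha,\varepsilon\in(0,1/2)$, deterministic polynomial-time single-pass algorithms compute the following in any $n$-vertex graph.

(a) An $\alpha$-matching cover, in space
$$O\!\left(\frac{n^2}{\max\{\log^{(\lceil C/\alpha^2\rceil)}n,\ \sqrt\alpha\,2^{c\log^*n}\}}\right).$$

(b) A $(1-\varepsilon)$-approximate maximum matching, in space
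$$O\!\left(\frac{n^2}{\max\{\log^{(\lceil C/\varepsilon^4\rceil)}n,\ \varepsilon\,2^{c\log^*n}\}}\right).$$

Taking $\varepsilon=\Theta((\log^*n)^{-1/4})$ in (b) gives a deterministic polynomial-time $(1-o(1))$-approximation in space
$$O\big(n^2/\operatorname{tow}(\lfloor\tfrac12\log^*n\rfloor)\big).$$
So the saving is a tower in $\log^*n$, where in [ABKL] it is polynomial or exponential in $\log^*n$.

**Theorem 2.** For every fixed $\eta>0$ and all large $n$, there is a bipartite RS graph with $n$ vertices per side and $n^{\Omega_\eta(1/\log\log\log n)}$ induced matchings, each of size at least $(1/2-\eta)n$.

**Corollary 3.** For every fixed $\delta>0$, a single-pass algorithm that outputs a $(2/3+\delta)$-approximate matching with probability at least $2/3$ needs $n^{1+\Omega_\delta(1/\log\log\log n)}$ bits.

For small fixed $c'$, the best known upper bound on the number of size-$c'n$ matchings in an RS graph is $n/\log^{(O(\log(1/c')))}n$. It follows from Fox's work [Fox]; see [FHS]. By Lemma 10 below, making the number of logarithms in Theorem 1(b) independent of $\varepsilon$ would improve that bound.

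This paper concerns streaming only. The dynamic result of [ABKL] was already improved by Liu [Liu], and I do not improve it further.

## 2. Two tools

Write $e_F(I)$ for the number of edges of $F$ inside $I$. The first lemma approximately covers all sparse sets by boundedly many sparse "containers". Its proof uses the Lovász–Szegedy approach to weak regularity [LS].

**Lemma 4.** Let $1/\delta\ge2$ be an integer. Put $\gamma=\delta^3/2$ and $N(\delta)=2^{(1+4/\gamma^2)^{16/\gamma^4}}$. Every $n$-vertex graph $F$ has a family $\mathcal C$ of at most $N(\delta)$ vertex sets such that:

1. $e_F(C)\le\delta n^2$ for all $C\in\mathcal C$;
2. if $e_F(I)\le\gamma n^2$, then $|I\setminus C|\le\delta n$ for some $C\in\mathcal C$.

If $N(\delta)\le\log n$, the family can be computed from adjacency queries in polynomial time and $n\operatorname{polylog}n$ space.

*Proof.* Let $A$ be the adjacency matrix divided by $n$, so its Frobenius norm is at most 1. Put $z_u=\sqrt n\,A^2e_u$. This is the image under $A$ of a vector of norm at most 1.

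Greedily choose a maximal set of centres whose vectors $z_u$ are pairwise more than $\gamma^2$ apart. Partition the vertices by assigning each to a centre within distance $\gamma^2$. The distances can be computed from codegrees.

At most $16/\gamma^4$ eigenvalues of $A$ exceed $\gamma^2/4$ in absolute value. Projecting onto their eigenvectors moves each $z_u$ by at most $\gamma^2/4$. The projected centres are therefore $\gamma^2/2$-separated points of a unit ball. By volume, there are at most $\log_2N(\delta)$ parts.

Let $\mathcal C$ consist of all unions of parts that span at most $\delta n^2$ edges. To prove property 2, let $P$ be the projection that averages over parts. Then $(\mathrm{Id}-P)A^2$ has Frobenius norm at most $\gamma^2$. In operator norm,
$$\|(\mathrm{Id}-P)A\|^2=\|(\mathrm{Id}-P)A^2(\mathrm{Id}-P)\|\le\gamma^2,$$
so $\|A-PAP\|\le2\gamma$.

Given $I$, put $f=P1_I$ and $C=\{u:f(u)\ge\delta\}$. Then $|I\setminus C|\le\delta n$, and
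$$2e_F(C)/n\le\delta^{-2}f^TAf\le\delta^{-2}\big(2e_F(I)/n+2\gamma n\big)\le2\delta n.\qquad\square$$

**Lemma 5.** In deterministic polynomial time and $O(\log n)$ working space, one can select $O(n^{7/4})$ edges $S\subseteq F$ such that every independent set $I$ of $S$ has $e_F(I)=O(n^{15/8})$.

*Proof.* Sample the edges 4-wise independently, using a seed of $O(\log n)$ bits, with a probability $p=\Theta(n^{-1/4})$ that is a power of two. Let $B$ be the symmetric matrix with entry $1-1[e\in S]/p$ on each edge $e$ of $F$, and zero elsewhere.

Closed 4-walks on four distinct vertices contribute zero in expectation. Hence
$$\mathbb E\operatorname{tr}B^4\le2n^3/p^2+n^2/p^3=O(n^{7/2}).$$
By Markov's inequality, some seed gives both $|S|=O(n^{7/4})$ and $\operatorname{tr}B^4=O(n^{7/2})$. Find it by enumeration. If $I$ is independent in $S$, then $2e_F(I)=1_I^TB1_I\le n\|B\|=O(n^{15/8})$. $\square$

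## 3. Sparsifying batches without accumulating error

**Proposition 6.** There is an absolute constant $C_0$ such that the following holds. Let $\alpha\in(0,1/2)$, let $k\ge2$ be an integer, and suppose that
$$n\ge\exp^{(h)}(k),\qquad h=\big\lceil C_0\min\{\alpha^{-2},\log(k/\alpha)\}\big\rceil.$$
Graphs $F_1,\dots,F_k$ on a common set of $n$ vertices arrive one at a time, with adjacency access only to the current graph. A deterministic algorithm selects $H_t\subseteq F_t$ when $F_t$ arrives, so that:

1. $|H_t|\le n^2/k^2$ for every $t$;
2. every independent set $I$ of $H=\bigcup_tH_t$ satisfies $\mu(G[I])\le\alpha n$, where $G=\bigcup_tF_t$.

It uses polynomial time and $n\operatorname{polylog}n$ working space.

The point is that the height $h$ can be taken independent of $k$.

We use $L$ levels of increasingly sparse containers. At each level we choose a distribution on containers and keep the edges that are often inside a random container. We then define vertex weights of total at most $2n$, such that a discarded edge lying in all the containers of $I$ has heavy endpoints. This bounds the matching that is lost.

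### Parameters

Put $\beta=1/(64\lceil1/\alpha\rceil)$. There are two weight rules, defined below. Rule A uses $L=1/(4\beta^2)$ levels, and Rule B uses $L=\lceil\log_{3/2}(k/\beta)\rceil$ levels. Use the rule with smaller $L$. Define
$$B_1=1,\qquad \delta_\ell=\frac{\beta}{2k^2LB_\ell},\qquad B_{\ell+1}=B_\ell\,N(\delta_\ell)^k.$$
Each level costs a bounded number of exponentials, so $B_{L+1}\le\exp^{(O(L))}(k)$.

Let $\mathcal C_{t,\ell}$ be the family given by Lemma 4 for $F_t$ and $\delta_\ell$. A **history at $(t,\ell)$** is a choice of $C_{s,j}\in\mathcal C_{s,j}$ for all $s\le t$ and $j<\ell$. There are at most $B_\ell$ such histories. It is essential that they involve no containers of level $\ell$.

### Prices and weights

When $F_t$ arrives, process $\ell=1,\dots,L$ in order. For every history at $(t,\ell)$, we will choose a probability distribution $\lambda$ on $\mathcal C_{t,\ell}$. The **price** of a vertex $u$ is
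$$a_{t,\ell}(u)=\Pr_{C\sim\lambda}[u\in C].$$

Each vertex also has a weight $w_{t,\ell}(u)$ and a nonnegative continuous function $\psi^u_{t,\ell}$ on $[0,1]$. Weights pass to the next level by
$$w_{t,\ell+1}(u)=1[u\in C_{t,\ell}]\;\psi^u_{t,\ell}\big(a_{t,\ell}(u)\big).\tag{1}$$
We omit $u$ when the vertex is fixed.

**Rule A.** Put $w_{1,1}=1$, and $w_{t,1}=0$ for $t>1$. Define
$$g(a)=1+\beta(1-2a),\qquad m^\ell_{s,t}=\min_{s\le t'\le t}a_{t',\ell},$$
$$\psi_{t,\ell}(a)=w_{t,\ell}\,g(a)+2\beta\sum_{s<t}w_{s,\ell}\,(m^\ell_{s,t-1}-a)_+,$$
$$R_{t,\ell}=\beta\sum_{s\le t}w_{s,\ell}\,(m^\ell_{s,t})^2.$$
One can view $R_{t,\ell}$ as weight held in reserve, to be released if the price falls later.

**Rule B.** Put $w_{t,1}=1/k$, $\psi_{t,\ell}(a)=w_{t,\ell}/(a+\beta)$ and $R_{t,\ell}=0$.

A history at $(t,\ell)$ restricts to a history at every $(s,j)$ with $s\le t$ and $j\le\ell$. By induction, it determines all the functions $\psi^u_{t,\ell}$ before $\lambda$ is chosen.

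Abbreviate these functions by $\psi_u$ and the prices by $a_u$. We choose $\lambda$ so that
$$\sum_{u\in C}\psi_u(a_u)\le\sum_ua_u\psi_u(a_u)+\frac n{kL}\qquad\text{for all }C\in\mathcal C_{t,\ell}.\tag{2}$$

Such a distribution exists even without the last term. Take $\lambda$ maximizing $\sum_u\int_0^{a_u}\psi_u$. The derivative towards the point mass at $C$ is $\sum_u\psi_u(a_u)(1[u\in C]-a_u)$, and it must be nonpositive. This is the optimality argument familiar from log-optimal portfolios [CT].

### The selected edges

The graph $H_t$ consists of the edges given by Lemma 5 for $F_t$, together with every $uv\in F_t$ such that
$$a_{t,\ell}(u)+a_{t,\ell}(v)>1+\beta\tag{3}$$
for some $\ell$ and some history at $(t,\ell)$.

An edge satisfying (3) lies inside $C\sim\lambda$ with probability greater than $\beta$. So one history contributes at most $\delta_\ell n^2/\beta$ edges. For $C_0$ large enough,
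$$|H_t|\le O(n^{7/4})+\sum_\ell B_\ell\delta_\ell n^2/\beta=O(n^{7/4})+\frac{n^2}{2k^2}\le\frac{n^2}{k^2}.$$

### Correctness

Let $I$ be independent in $H$. By Lemma 5 and the lower bound on $n$, we have $e_{F_t}(I)\le\delta_\ell^3n^2/2$ for all $t,\ell$. Choose $C_{t,\ell}\in\mathcal C_{t,\ell}$ with $|I\setminus C_{t,\ell}|\le\delta_\ell n$. From now on, all prices and weights refer to these choices.

Call a vertex **good** if it lies in all the chosen containers. At most $kL\delta_1n\le\alpha n/2$ vertices of $I$ are not good. For each vertex, define
$$W_{t,\ell}=\sum_{s\le t}w_{s,\ell},\qquad Z=W_{k,L+1}+\sum_{\ell=1}^LR_{k,\ell}.$$

**Claim 1.** $\sum_uZ(u)\le2n$.

*Proof.* With $R_{0,\ell}=0$, both rules satisfy
$$a_{t,\ell}\,\psi_{t,\ell}(a_{t,\ell})\le w_{t,\ell}+R_{t-1,\ell}-R_{t,\ell}.\tag{4}$$
This is immediate for Rule B. For Rule A, the term with $w_{t,\ell}$ is handled by
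$$1-\beta a^2-ag(a)=(1-a)(1-\beta a)\ge0.$$
The other terms are handled by $2a(m-a)\le m^2-a^2$ for $0\le a\le m$.

Combining (1), (2) and (4) gives
$$\sum_uw_{t,\ell+1}\le\sum_u\big(w_{t,\ell}+R_{t-1,\ell}-R_{t,\ell}\big)+\frac n{kL}.$$
Sum over $t$ and $\ell$, and use $W_{k,1}=1$. $\square$

**Claim 2.** If $u,v$ are good and $uv\in F_t\setminus H_t$, then $Z(u)+Z(v)\ge1/(16\beta)$.

*Proof.* Write $a_\ell=a_{t,\ell}$. Since the edge was not selected, $a_\ell(u)+a_\ell(v)\le1+\beta$ at every level.

*Rule A.* For a good vertex, the indicator in (1) is always 1. Telescoping gives, for every $\tau\le k$,
$$W_{\tau,\ell+1}=\sum_{s\le\tau}w_{s,\ell}\,g(m^\ell_{s,\tau}).\tag{5}$$
Since $g$ is positive and decreasing, (5) with $\tau=t$ implies
$$W_{t,\ell}\ge x_\ell:=\prod_{j<\ell}g(a_j).$$

Now use (5) with $\tau=k$, together with the identity $g(m)+\beta m^2-1=\beta(1-m)^2$:
$$\begin{aligned}
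Z&=1+\sum_\ell\big(W_{k,\ell+1}+R_{k,\ell}-W_{k,\ell}\big)\\
&=1+\beta\sum_\ell\sum_{s\le k}w_{s,\ell}(1-m^\ell_{s,k})^2\\
&\ge1+\beta\sum_\ell x_\ell(1-a_\ell)^2.
\end{aligned}$$
The last step keeps only the terms $s\le t$, for which $m^\ell_{s,k}\le a_\ell$.

We have $x_{\ell+1}-x_\ell=\beta x_\ell\big((1-a_\ell)^2-a_\ell^2\big)$. So the last expression also equals $x_{L+1}+\beta\sum_\ell x_\ell a_\ell^2$. Averaging the two forms and using $a^2+(1-a)^2\ge1/2$ gives
$$Z\ge\frac\beta4\sum_{\ell=1}^Lx_\ell.$$

If $a,a'\in[0,1]$ and $a+a'\le1+\beta$, then
$$g(a)g(a')=1+2\beta(1-a-a')+\beta^2(1-2a)(1-2a')\ge1-3\beta^2.$$
Hence $x_\ell(u)x_\ell(v)\ge1-3L\beta^2=1/4$, and so $x_\ell(u)+x_\ell(v)\ge1$. It follows that $Z(u)+Z(v)\ge\beta L/4=1/(16\beta)$.

*Rule B.* A good vertex has $Z\ge k^{-1}\prod_\ell(a_\ell+\beta)^{-1}$. Also,
$$(a_\ell(u)+\beta)(a_\ell(v)+\beta)\le\big((1+3\beta)/2\big)^2\le(2/3)^2.$$
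Therefore $Z(u)+Z(v)\ge(2/k)(3/2)^L\ge2/\beta$. $\square$

No edge of $G[I]$ belongs to $H$. By the two claims, a matching in $G[I]$ has at most $32\beta n\le\alpha n/2$ edges with both endpoints good. It has at most $\alpha n/2$ other edges. Thus $\mu(G[I])\le\alpha n$.

### Time and space

Under either rule, $W_{k,\ell+1}\le W_{k,\ell}/\beta$. So $\Lambda=\beta^{-L-1}$ bounds both the values and the Lipschitz constant of every $\psi_u$.

Put $D=3kL\Lambda B_{L+1}$. Round the maximizer above to a distribution whose probabilities are multiples of $1/D$. Each price changes by at most $B_{L+1}/D$. The difference of the two sums in (2) then changes by at most $3\Lambda nB_{L+1}/D=n/(kL)$.

We can therefore find a distribution satisfying (2) by trying at most $(D+1)^{B_{L+1}}$ candidates. This number is $\exp^{(O(L))}(k)$, so it is at most $\log n$ when $C_0$ is large.

The algorithm stores all containers and one distribution per history. It recomputes prices and weights from these, using rationals of $\operatorname{polylog}n$ bits. This takes polynomial time and $n\operatorname{polylog}n$ space, and completes the proof of Proposition 6. $\blacksquare$

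## 4. Proof of Theorem 1

### (a) Matching covers

Replace each arriving edge $uv$ by the two edges $(u,0)(v,1)$ and $(v,0)(u,1)$ of the bipartite double cover. Cut this stream into $k$ batches of at most $\lceil n^2/k\rceil$ edges. Buffer one batch at a time, and apply Proposition 6 on $2n$ vertices with parameter $\alpha/2$. Let $H$ be the projection of the selected edges to $G$.

We check that $H$ is a matching cover, as in [GKK, ABKL]. Fix disjoint sets $A,B$. By Kőnig's theorem, $H[A,B]$ has a vertex cover $X$ of size $\mu(H[A,B])$. The set
$$\big((A\setminus X)\times\{0\}\big)\cup\big((B\setminus X)\times\{1\}\big)$$
contains no selected edge. Hence $\mu(G[A\setminus X,B\setminus X])\le\alpha n$, and so $\mu(G[A,B])\le|X|+\alpha n$.

The buffer and the selected graph have $O(n^2/k)$ edges. Store each as a sorted list, encoding a gap $z$ between consecutive entries in $O(1+\log z)$ bits. By concavity, this takes $O(n^2\log k/k)=O(n^2/\sqrt k)$ bits. Insertions and lookups take polynomial time.

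For a small enough constant $c$, each of the following choices satisfies the hypothesis of Proposition 6, provided it is at least 2:
$$k=\big\lfloor\log^{(\lceil4C_0/\alpha^2\rceil)}n\big\rfloor,\qquad k=\big\lfloor\alpha\,2^{2c\log^*n}\big\rfloor.$$
Use the larger one. For the first choice, one more logarithm absorbs the square root. If both are below 2, store the adjacency matrix. This proves (a).

### (b) Multiplicative approximation

We first reduce to $O(\mu/\varepsilon)$ vertices, where $\mu=\mu(G)$, by a greedy kernel. Put $b=\lceil4/\varepsilon\rceil$. Initially no vertex is active. Process each arriving edge as follows.

1. Update a greedy maximal matching, and activate all its vertices. The edge now has a matched endpoint $u$. Call its other endpoint $v$.
2. If $v$ is inactive and $u$ has fewer than $b$ leaves, activate $v$ and make it a *leaf* of $u$.
3. If both endpoints are active, put the edge in $G'$. Otherwise discard it.

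At most $2(b+1)\mu$ vertices become active, and different vertices have disjoint sets of leaves.

Let $M$ be a maximum matching of $G$. Every discarded edge of $M$ has an endpoint with $b$ leaves. At most $2\mu/b$ of these endpoints have all their leaves in $V(M)$. Rematch each of the others to one of its leaves outside $V(M)$. This shows that $\mu(G')\ge(1-\varepsilon/2)\mu$.

Number the vertices in order of activation. For each power of two $q<2n$, run part (a) on the subgraph of $G'$ induced by the first $q$ numbers, with $\alpha=\varepsilon/(8(b+1))$.

If $\mu>0$, the least $q$ that includes all active vertices is at most $4(b+1)\mu$. Its cover contains a matching of size at least $\mu(G')-\alpha q\ge(1-\varepsilon)\mu$. Find one by Edmonds' algorithm, which needs $O(n\log n)$ bits beyond adjacency access.

The copies with $q<\sqrt n$ use $O(n)$ bits in total. For $q\ge\sqrt n$, the saving in (a) is at least a constant times its value at $n$. Summing over $q$ and using $\alpha=\Theta(\varepsilon^2)$ proves (b). $\blacksquare$

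## 5. Proof of Theorem 2

This section has its own notation. Fix $0<\eta<1/20$; implicit constants may depend on $\eta$. We construct matchings of size at least $(1/2-10\eta)n$, which suffices.

As in [F+, GKK], vertices are lattice points, edges are translations, and each matching joins two families of periodic slabs. The new idea is that the slabs inspect only a small sample of the label of an edge. Extra coordinates certify that this sample is representative. Almost every vertex passes the certifying tests, so the tests barely shrink the matchings.

### Parameters and labels

Fix a power of two $Q\ge1+1/\eta$, and let $d$ be a large power of four. Let $r=2^m$ be the largest power of two with $(rQ^r)^{20}\le\sqrt d$. Then $r=\Theta(\log d)$. Put
$$T_i=rQ^{r/2^i}\quad(0\le i\le m),\qquad R_0=\sqrt d,\qquad R_i=T_i^{20}\quad(1\le i\le m),$$
$$p_i=R_i/\sqrt d,\qquad\kappa_i=R_i/R_{i+1}.$$
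Each $\kappa_i$ is a positive integer, and
$$T_i\ge r,\qquad R_{i+1}\ge T_i^{10},\qquad\log R_i=O(\log T_i).\tag{6}$$

We use two codes.

- Let $q=\lceil4^{1/\eta}\rceil$. There are $2^d$ words in $[q]^d$ such that any two agree in at most $\eta d$ positions. Indeed, a greedy choice excludes at most $2^dq^{(1-\eta)d}$ words per step.
- There is a map $E:[q]^r\to\{\pm1\}^b$ with $b=O(r)$ such that $|\langle E(z),E(z')\rangle|\le\eta b$ for all $z\ne z'$. A random map works, by Hoeffding's inequality.

A **label** is a $d\times r$ array $s=(s_{a,j})$ whose columns belong to the first code. There are $2^{dr}$ labels, and each will give one matching. Write $s_a$ for row $a$.

### Translations

At stage $i$, partition $[r]$ into $2^i$ consecutive blocks of length $r/2^i$. For $i<m$, define $v_i(s_a)\in\mathbb Z^{2^iq+1}$ by
$$v_i(s_a)_{J,c}=\sum_{j\in J}Q^{\max J-j}\,1[s_{a,j}=c],\qquad v_i(s_a)_*=1,$$
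where $J$ ranges over the blocks and $c$ over $[q]$. Its Euclidean norm is at most $T_i$.

Let $W$ be a random chain $[d]=W_0\supseteq W_1\supseteq\dots\supseteq W_m$, where each element of $W_i$ is kept in $W_{i+1}$ independently with probability $1/\kappa_i$. Thus $\Pr[a\in W_i]=p_i$.

Call a chain **admissible** if $\big||W_m|-p_md\big|\le\eta p_md$. Since $p_md\ge\sqrt d$, this holds with probability $1-o(1)$ as $d\to\infty$. Define
$$\zeta_{i,a}=1[a\in W_i]-\kappa_i1[a\in W_{i+1}].$$
Then $\mathbb E\zeta_{i,a}=0$, $\mathbb E\zeta_{i,a}^2\le p_i\kappa_i$ and $|\zeta_{i,a}|\le\kappa_i$.

The integer vector $\Delta(s,W)$ has the following components, for $a\in[d]$:
$$\Delta_{i,a}=\zeta_{i,a}\,v_i(s_a)\quad(i<m),\qquad\Delta_{m,a}=1[a\in W_m]\,E(s_a).$$

On the integer lattice with these coordinates, take the discrete Gaussian distribution
$$\gamma(x)\propto\exp\Big(-\sum_{i,a}\frac{\|x_{i,a}\|^2}{2\sigma_i^2}\Big),$$
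where $\sigma_i^2=R_i\kappa_iT_i^3$ for $i<m$, and $\sigma_m^2=R_m^2br$.

The coordinates are independent. Those of stage $i$ have mean zero, variance $O(\sigma_i^2)$ and entropy $O(\log\sigma_i)$. Stage $i$ has $O(2^id)$ coordinates, and $\log\sigma_i=O(r/2^i+m)$. So the entropy of $\gamma$ is
$$\mathcal H=O\Big(d\sum_{i=0}^m(r+2^im)\Big)=O(drm).\tag{7}$$

**Lemma 7.** Fix a label $s$. Draw $x\sim\gamma$ and $W$ independently, and let $\nu$ be the law of $x+\Delta(s,W)$. The total variation distance between $\nu$ and $\gamma$ is $o(1)$, uniformly in $s$.

*Proof.* Let $\Delta,\Delta'$ be independent copies of the translation. Put
$$Y_{i,a}=\langle\Delta_{i,a},\Delta'_{i,a}\rangle/\sigma_i^2,\qquad Y_a=\sum_{i=0}^mY_{i,a}.$$
Completing the square gives
$$\frac{\gamma(x-\Delta)\gamma(x-\Delta')}{\gamma(x)}=\gamma(x-\Delta-\Delta')\,e^{\sum_aY_a}.$$
The translations are integral, and the variables $Y_a$ are independent. Hence
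$$\sum_x\frac{\nu(x)^2}{\gamma(x)}=\prod_a\mathbb Ee^{Y_a}.$$

For $i<m$ we have $\mathbb EY_{i,a}=0$, and
$$|Y_{i,a}|\le\frac{\kappa_i^2T_i^2}{\sigma_i^2}\le\frac1r,\qquad\mathbb EY_{i,a}^2\le\frac{(p_i\kappa_i)^2T_i^4}{\sigma_i^4}\le\frac1{dr^2}.$$
The variable $Y_{m,a}$ equals $1/(R_m^2r)$ with probability $p_m^2$ and is otherwise zero. So it has mean $1/(dr)$, absolute value at most $1/r$, and second moment at most $1/(dr^2)$.

Thus $|Y_a|\le(m+1)/r\le1$. Using $e^y\le1+y+y^2$ on $[-1,1]$, the product is at most
$$\exp\big(1/r+(m+1)^2/r^2\big)=1+o(1).$$
The lemma follows by Cauchy–Schwarz. $\square$

### Tests

Fix a label $\theta$. For $i<m$ and $j\in[r]$, let $J$ be the stage-$i$ block containing $j$. Define
$$h_{i,j,a}=\sum_{j'\in J,\ j'<j}Q^{\max J-j'}\,1[\theta_{a,j'}=\theta_{a,j}],$$
$$\Phi_{i,j}(x)=Q^{j-\max J}\sum_a\Big((x_{i,a})_{J,\theta_{a,j}}-h_{i,j,a}\,(x_{i,a})_*\Big).$$
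Call $x$ **$\theta$-typical** if $|\Phi_{i,j}(x)|\le p_id/r$ for all $i<m$ and $j\in[r]$.

**Lemma 8.** A point $x\sim\gamma$ is $\theta$-typical with probability $1-o(1)$, uniformly in $\theta$.

*Proof.* The variable $\Phi_{i,j}(x)$ has mean zero and variance $O(dT_i^2\sigma_i^2)$. By Chebyshev's inequality and (6), one test fails with probability
$$O\big(T_i^2\sigma_i^2r^2/R_i^2\big)=O\big(T_i^5r^2/R_{i+1}\big)=O(r^{-3}).$$
There are $mr$ tests. $\square$

The slabs will be defined by the linear functional
$$\Psi_\theta(x)=\frac1{2bp_md}\sum_a\langle x_{m,a},E(\theta_a)\rangle.$$

**Lemma 9.** Let $y=x+\Delta(s,W)$, where $W$ is any admissible chain.

1. If $s=\theta$, then $|\Psi_\theta(y-x)-1/2|\le\eta/2$.
2. If $s\ne\theta$ and both $x$ and $y$ are $\theta$-typical, then $|\Psi_\theta(y-x)|\le3\eta$.

*Proof.* In the first case, $\Psi_\theta(y-x)=|W_m|/(2p_md)$, and admissibility gives the claim.

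In the second case, let $j$ be the first column in which $s$ and $\theta$ differ. Let $J_i$ be the stage-$i$ block containing $j$, and put
$$f_i(a)=\sum_{j'\in J_i,\ j'\ge j}Q^{j-j'}\,1[s_{a,j'}=\theta_{a,j}].$$
The blocks are nested, so
$$f_0(a)\ge f_1(a)\ge\dots\ge f_m(a)=1[s_{a,j}=\theta_{a,j}].$$
By the distance of the first code,
$$\sum_af_0(a)\le\eta d+d/(Q-1)\le2\eta d.$$

The labels agree in all columns before $j$. Hence $h_{i,j,a}$ cancels the contribution of those columns exactly, and
$$\Phi_{i,j}(y-x)=\sum_a\zeta_{i,a}f_i(a).$$
By typicality, this has absolute value at most $2p_id/r$. Divide by $p_id$ and use $f_{i+1}\le f_i$ to get
$$\frac1{p_{i+1}d}\sum_{a\in W_{i+1}}f_{i+1}(a)\le\frac1{p_id}\sum_{a\in W_i}f_i(a)+\frac2r.$$
Iterating over the stages gives, for large $d$,
$$\sum_{a\in W_m}f_m(a)\le(2\eta+2m/r)\,p_md\le3\eta p_md.$$

So at most $3\eta p_md$ rows $a\in W_m$ have $s_a=\theta_a$. Every other row has $|\langle E(s_a),E(\theta_a)\rangle|\le\eta b$. Therefore
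$$|\Psi_\theta(y-x)|\le\tfrac12\big(3\eta+\eta(1+\eta)\big)\le3\eta.\qquad\square$$

### The graph

Let $\Omega=\{x:\gamma(x)\ge2^{-\mathcal H/\eta}\}$. Markov's inequality applied to $\log_2(1/\gamma(x))$ gives $\gamma(\Omega)\ge1-\eta$.

Take any $n\ge2^{\mathcal H/\eta}/\eta$. On each side of the graph, place $\lfloor n\gamma(x)\rfloor\ge(1-\eta)n\gamma(x)$ copies of every $x\in\Omega$. Add isolated vertices to reach $n$ vertices per side.

For an offset $\omega_\theta\in[0,1)$, let $A_\theta$ and $B_\theta$ be the sets of $\theta$-typical points $x\in\Omega$ for which $\Psi_\theta(x)+\omega_\theta \bmod 1$ lies in
$$[2\eta,\ \tfrac12-2\eta]\qquad\text{and}\qquad[\tfrac12+2\eta,\ 1-2\eta],$$
respectively. These arcs are at circular distance $4\eta$. By Lemma 9(2),
$$\big(x,\ x+\Delta(s,W)\big)\notin A_\theta\times B_\theta\quad\text{whenever $s\ne\theta$ and $W$ is admissible.}\tag{8}$$

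Now draw $x\sim\gamma$ and $W$ independently, and put $y=x+\Delta(\theta,W)$. For a uniformly random offset, $\Psi_\theta(x)+\omega_\theta\bmod1$ lies in $[3\eta,1/2-3\eta]$ with probability $1/2-6\eta$. By Lemmas 7, 8 and 9(1), we can therefore fix $\omega_\theta$ so that
$$\Pr[x\in A_\theta,\ y\in B_\theta,\ W\text{ admissible}]\ge1/2-8\eta-o(1).$$

Restrict the law of $(x,y)$ to this event, and multiply it by $\min\{1,\gamma(y)/\nu(y)\}$. By Lemma 7, the multiplication removes only $o(1)$ mass. The resulting measure $\pi$ has both marginals at most $\gamma$, and total mass at least $1/2-9\eta$.

Spread weight $(1-\eta)n\,\pi(x,y)$ evenly over the pairs consisting of a left copy of $x$ and a right copy of $y$. This is a fractional matching of value at least $(1/2-10\eta)n$. By integrality of the bipartite matching polytope, its support contains a matching $M_\theta$ of size $\lceil(1/2-10\eta)n\rceil$.

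Let the graph be $\bigcup_\theta M_\theta$. Every edge of $M_\theta$ joins a copy of a point of $A_\theta$ to a copy of a point of $B_\theta$. By (8), no edge of another $M_s$ does so. Hence the $2^{dr}$ matchings are edge-disjoint and induced.

By (7), the construction works whenever $\log n\ge K\,d\log d\log\log d$, for some constant $K=K(\eta)$. Given a large $n$, take the largest power of four $d$ satisfying this inequality. Then
$$dr=\Omega(d\log d)=\Omega\!\left(\frac{\log n}{\log\log\log n}\right).\qquad\blacksquare$$

## 6. The space lower bound

The following reduction is due to [GKK]. A proof is included for completeness.

**Lemma 10.** Fix $c,\delta>0$. Suppose a bipartite RS graph with $n$ vertices per side has $t$ induced matchings of size $\lceil cn\rceil$. Then any single-pass algorithm for $4n$-vertex graphs that achieves ratio $\frac{2-2c}{2-c}+\delta$ with probability at least $2/3$ uses $\Omega_{c,\delta}(nt)$ bits.

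*Proof.* We ignore rounding. Delete each edge independently with probability $\delta/4$, and let $X_i$ be what remains of the $i$-th matching $M_i$. Stream these edges, and let $\Pi$ be the resulting memory state.

Then choose $i$ uniformly, and stream a new pendant edge at each of the $2(1-c)n$ vertices outside $V(M_i)$. By averaging, we may fix the algorithm's random bits.

With probability $1-o(1)$, the maximum matching has size at least $(2-c-\delta/2)n$. Since $M_i$ is induced, any matching has at most $2(1-c)n$ edges outside $M_i$.

Let $\mathcal E_i$ be the event that the output computed from $(\Pi,i)$ contains at least $\delta n/2$ edges of $M_i$, and that all its edges in $M_i$ belong to $X_i$. The two bounds above show that the average of $\Pr[\mathcal E_i]$ over $i$ is at least $2/3-o(1)$.

If $X_i$ were independent of $\Pi$, this event would have probability at most $(1-\delta/4)^{\delta n/2}$. By data processing for relative entropy, the mutual information satisfies
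$$I(X_i;\Pi)\ge\Pr[\mathcal E_i]\cdot\Omega(\delta^2n)-1.$$
The $X_i$ are independent, so the entropy of $\Pi$ is at least $\sum_iI(X_i;\Pi)=\Omega(\delta^2nt)$. $\square$

The ratio $(2-2c)/(2-c)$ tends to $2/3$ as $c\to1/2$. Theorem 2 and Lemma 10 therefore give Corollary 3. $\blacksquare$
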